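# Caffarelli's alternative for the p‑Laplacian holds in the plane and can fail in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonnegative solutions of $\Delta_pu=f\,u^q\chi_{\{u>0\}}$, where $1<p<\infty$, $0\le q<p-1$, and $f>0$ is Hölder continuous. The case $q=0$ is the $p$‑obstacle problem. For $p=2$, $q=0$, Caffarelli proved that at every free boundary point either the free boundary is smooth or the contact set has density zero. We prove this alternative in the plane for all $p$ and $q$. We show that it is false for the $p$‑obstacle problem whenever $1<p<2$ and $n\ge4$: there is a homogeneous solution whose contact set is a solid double cone. In every dimension we show that the free boundary has locally finite $\mathcal H^{n-1}$ measure and that the alternative holds $\mathcal H^{n-1}$‑almost everywhere.

## 1. Introduction

El Hajj, Jeon and Shahgholian [EJS] construct solutions of free boundary systems such as
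$$
\Delta_{p_1}u=f_1k_1(v)\,u^{a_1}\chi_{\{u>0\}},\qquad \Delta_{p_2}v=f_2k_2(u)\,v^{a_2}\chi_{\{v>0\}}. \tag{S}
$$
They leave the $C^{1,\alpha}$ regularity of the free boundary as an open problem. On the set $\{v>0\}$, the first equation has the form
$$
\Delta_pu=f\,u^q\chi_{\{u>0\}},\qquad u\ge0\quad\text{in an open set }D\subset\mathbb R^n. \tag{1}
$$
For $p\neq2$, the basic regularity question has been open already for this scalar equation, even with $f\equiv1$ and $q=0$. That question is the subject of this paper.

We assume $n\ge2$, $1<p<\infty$, $0\le q<p-1$ and $0<f\in C^{0,\alpha}_{\rm loc}(D)$. Solutions are continuous weak solutions in $W^{1,p}_{\rm loc}$. We write $K=\{u=0\}$ and $\Gamma=D\cap\partial\{u>0\}$.

### Previous results

For $p=2$, $q=0$, Caffarelli [C1, C2] proved that at each point of $\Gamma$ either $\Gamma$ is locally a $C^{1,\sigma}$ hypersurface or $K$ has density zero. For $p=2$ and $0<q<1$, see Alt–Phillips [AP] and Wu–Yu [WY]. These proofs rest on the convexity of entire solutions.

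For $p\ne2$ the following is known.

- Optimal growth, nondegeneracy and porosity of $\Gamma$ are due to Karp, Kilpeläinen, Petrosyan and Shahgholian [KKPS]. For $q>0$, see da Silva–Salort [dSS].
- For $q=0$, $p>2$ and Lipschitz $f$, Lee and Shahgholian [LS] proved that $\Gamma$ has locally finite $\mathcal H^{n-1}$ measure. This was extended to $1<p<2$ and to other operators in [CLR, CLRT]. These proofs differentiate the equation.
- For $q=0$, $p>2$ and $f\equiv1$, Andersson [A] proved that $\Gamma$ is a $C^{1,\sigma}$ graph near flat points and near $\mathcal H^{n-1}$‑almost every point.

To my knowledge, Caffarelli's alternative had been neither proved nor disproved for (1), for any $p\ne2$ in any dimension $n\ge2$.

Singular examples are known for two different problems. Figalli, Krummel and Ros‑Oton [FKR] found corners for $\min\{-\Delta_pu,u-\varphi\}=0$ at critical points of the obstacle $\varphi$; for $p\neq2$ that problem does not reduce to (1). Savin and Yu [SY] found singular cones for $p=2$ and $q<0$, where the energy is not convex.

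### Results

Set
$$
\beta=\frac p{p-1-q},\qquad s=(\beta-1)(p-1)=1+q\beta\ge1 .
$$
Write $u=\kappa w^\beta$, where $\kappa>0$ is defined by $\kappa^q=s(\kappa\beta)^{p-1}$. In $\{w>0\}$, equation (1) becomes
$$
w\,\Delta_pw=s\,(f-|\nabla w|^p). \tag{2}
$$
For $y\in\Gamma$ let $w_{y,r}(x)=f(y)^{-1/p}\,w(y+rx)/r$. A *blow‑up* at $y$ is a locally uniform limit of $w_{y,r_j}$ with $r_j\to0$. We call $y$ *regular* if some blow‑up equals $(x\cdot e)_+$ with $|e|=1$.

**Theorem 1 (the plane).** Let $n=2$. At every $x_0\in\Gamma$ exactly one of the following holds.

1. The point $x_0$ is regular. Near $x_0$, the set $\Gamma$ is a $C^{1,\sigma}$ curve, with $K$ on one side and $\{u>0\}$ on the other.
2. The set $K\cap B_r(x_0)$ lies in a strip of width $o(r)$, so $K$ has density zero at $x_0$. Every blow‑up either equals $|x\cdot e|$ for some unit vector $e$, or vanishes only at the origin.

Moreover, if $D=\mathbb R^2$ and $f\equiv1$, then $K$ is convex. No growth assumption is needed for this.

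**Theorem 2 (singular cones).** Let $1<p<2$, $n\ge4$ and
$$
(n-3)(2-p)>pq\beta. \tag{3}
$$
Then (1) with $f\equiv1$ has a solution in $\mathbb R^n$, homogeneous of degree $\beta$, with
$$
K=\{(x',x_n):\ |x_n|\ge T|x'|\}\qquad\text{for some }T\in(0,\infty).
$$
Thus $K$ has positive density at the origin, and $\Gamma$ is not a manifold there.

For the $p$‑obstacle problem, (3) holds for **all** $1<p<2$ and $n\ge4$. So Caffarelli's theorem fails for $p$ arbitrarily close to $2$, although the energy is strictly convex. Adding dummy variables gives an $(n-4)$‑dimensional set of such singular points. For any $p<2$ and $0<q<p-1$, condition (3) holds in all large dimensions.

**Theorem 3 (all dimensions).** Let $n\geq 2$.

(a) Near a regular point, $\Gamma$ is a $C^{1,\sigma}$ hypersurface of regular points, with $K$ on one side and $\{u>0\}$ on the other. Here $\sigma=\sigma(n,p,q,\alpha)>0$.

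(b) $\Gamma$ has locally finite $\mathcal H^{n-1}$ measure.

(c) $\mathcal H^{n-1}$‑almost every point of $\Gamma$ is either regular or a point where $K$ has density zero.

Theorem 3 extends the theory of [LS, A] to all $p$ and $q$ and to coefficients that are only Hölder continuous.

**Corollary 4 (systems).** Let $(u,v)$ be a nonnegative $C^1$ weak solution of (S) with $0\le a_1<p_1-1$. Assume that $f_1$ is positive and locally Hölder, and that $k_1$ is positive and locally Hölder on $(0,\infty)$. Then Theorems 1 and 3 apply to $\partial\{u>0\}$ in $\{v>0\}$.

On the other hand, let $1<p<2$, $a\ge0$, $b>0$, and suppose $q=a+b<p-1$ satisfies (3). Then the system
$$
\Delta_pu=v^bu^a\chi_{\{u>0\}},\qquad \Delta_pv=u^bv^a\chi_{\{v>0\}}
$$
has a solution whose free boundary is singular at a point where the contact set has positive density.

*Proof.* For the first part take $D=\{v>0\}$ and $f=f_1k_1(v)$. For the second take $u=v$ from Theorem 2. ∎

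**What is not proved.** For $p\ne2$, I do not decide the pointwise alternative when $n\ge3$ and (3) fails. This includes $n=3$, and also $p>2$ with $n\geq3$. No regularity is claimed at common zeros of $u$ and $v$ in (S).

**Methods.** Theorem 2 is proved by shooting. For $q=0$, the linearization at the cylindrical solution $c|x'|^{p/(p-1)}$ has a quadratic solution $x_n^2-C|x'|^2$. Its degree $2$ is below the natural degree $p/(p-1)$ exactly when $p<2$, and this is the source of the cone.

Theorems 1 and 3 use a sharp gradient bound in place of second derivative estimates. The bound is of the type introduced by Modica [M]; see also [CGS]. In the plane, it combines with the comparison principle to give convexity of the contact set. The flatness argument follows the scheme of De Silva [D] and De Silva–Savin [DS]; see also Zahl [Z] for fully nonlinear equations.

## 2. Preliminaries

We use linear elliptic theory [GT] and the following standard facts.

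- **Gradient estimates** [DiB, T]. Bounded weak solutions of $\Delta_pv=g\in L^\infty$ satisfy interior $C^{1,\gamma}$ estimates for some $\gamma\in(0,1)$.
- **Harnack inequality** [Se]. If $v\ge0$ and $|\Delta_pv|\le2(1+v^{p-1})$ in $B_1$, then $\sup_{B_{1/2}}v\le C(1+v(0))$. A nonnegative $p$‑harmonic function in a ball that vanishes at a point vanishes identically.
- **Analyticity.** If $f$ is constant, a solution of (2) is real analytic wherever $w>0$ and $\nabla w\ne0$.

Constants called *universal* depend only on $n,p,q$.

For locally bounded measurable $f\geq 0$, call $w\ge0$ an *$f$‑solution* if $\kappa w^\beta$ solves (1). Then $w(y+r\,\cdot)/r$ is an $f(y+r\,\cdot)$‑solution, and $\lambda w$ is a $\lambda^pf$‑solution. The values of $f$ on $\{w=0\}$ are irrelevant. An *entire solution* means a $1$‑solution in $\mathbb R^n$. Put
$$
N[\phi]=\phi\,\Delta_p\phi+s|\nabla\phi|^p .
$$

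**Lemma 5.**

(a) Let $\phi\ge0$ be locally Lipschitz. Suppose that in $\{\phi>0\}$ it is $C^2$, its gradient does not vanish, and $N[\phi]$ is bounded and nonnegative. Then $\phi$ is an $(N[\phi]/s)$‑solution.

(b) Let $w_i\in C(\overline U)$ be $f_i$‑solutions in a bounded open set $U$, with $f_1\ge f_2\ge0$. If $w_1\le w_2$ on $\partial U$, then $w_1\le w_2$ in $U$.

*Proof.* (a) In $\{\phi>0\}$ we have
$$
\Delta_p(\kappa\phi^\beta)=(\kappa\beta)^{p-1}\phi^{s-1}N[\phi]=s^{-1}N[\phi]\,(\kappa\phi^\beta)^q .
$$
Test this with $\zeta\min\{1,(\phi/\varepsilon-1)_+\}$, where $\zeta\in C_c^\infty$. Since $|\nabla(\kappa\phi^\beta)|^{p-1}\le C\phi^s$, the derivative of the second factor contributes at most
$$
C\varepsilon^{s-1}\,|\{\varepsilon<\phi<2\varepsilon\}\cap\operatorname{supp}\zeta| .
$$
This tends to zero because $s\ge1$.

(b) Let $u_i=\kappa w_i^\beta$. Test the difference of the equations with $(u_1-u_2-\varepsilon)_+$. Use the strict monotonicity of $\xi\mapsto|\xi|^{p-2}\xi$ and the monotonicity of $t\mapsto t^q\chi_{\{t>0\}}$. ∎

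In particular, $(x\cdot e)_+$ and $|x\cdot e|$ are entire solutions when $|e|=1$. Also $c_0|x|$ is a $\frac12$‑solution when $c_0^p(s+n-1)=s/2$.

The next lemma is essentially known [KKPS, dSS]. We include the short proof.

**Lemma 6.** Let $w$ be an $f$‑solution in $D$ with $\frac12\le f\le2$. There is a universal $L\ge2$ such that the following hold.

(a) If $w(x)>0$ and $\overline B_{w(x)}(x)\subset D$, then $|\nabla w(x)|\le L$. If $w(y)=0$ and $B_R(y)\subset D$, then $w$ is $L$‑Lipschitz in $B_{R/(L+1)}(y)$.

(b) If $y\in\overline{\{w>0\}}$ and $\overline B_r(y)\subset D$, then $\max_{\overline B_r(y)}w\ge c_0r$.

(c) $K$ has upper density less than $1$ at each point of $\Gamma$. Hence $|\Gamma|=0$.

(d) Let $w_j$ be $f_j$‑solutions with $w_j\to w_\infty$ and $f_j\to1$ locally uniformly. Then:

- $w_\infty$ is a $1$‑solution;
- $w_j\to w_\infty$ in $C^1_{\rm loc}(\{w_\infty>0\})$;
- on each compact subset of the interior of $\{w_\infty=0\}$, $w_j$ vanishes for large $j$.

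Consequently $\chi_{\{w_j>0\}}\to\chi_{\{w_\infty>0\}}$ and $\nabla w_j\to\nabla w_\infty$ almost everywhere, and interior limits of free boundary points of $w_j$ are free boundary points of $w_\infty$.

*Proof.* (a) Rescale so that $x=0$ and $w(0)=1$. The Harnack inequality bounds $u$ in $B_{1/2}$, and the gradient estimate then bounds $\nabla w(0)$. For the second claim, follow a ray from $y$. As long as $w(x)<R-|x-y|$, the first claim applies and gives $w(x)\le L|x-y|$. So that strict inequality persists for $|x-y|<R/(L+1)$, and the gradient bound holds there.

(b) If $w(y)>0$, compare $w$ with $c_0|x-y|$ in $B_r(y)$. The general case follows by continuity.

(c) By (a) and (b), for $y\in\Gamma$ and small $r$, the set $B_{2r}(y)\cap\{w>0\}$ contains a ball of radius $c_0r/L$.

(d) The gradient estimate gives $u_j\to u_\infty$ in $C^1_{\rm loc}$. So (a) and (b), and therefore (c), hold for $w_\infty$. The vanishing statement follows from (b) applied to $w_j$. Hence the characteristic functions converge almost everywhere, and we can pass to the limit in (1). ∎

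Thus blow‑ups exist along a subsequence of any sequence $r_j\to0$. They are entire solutions with $0$ on their free boundary.

## 3. Singular cones: proof of Theorem 2

### The ODE

Put $\ell=n-2\ge2$ and $r=|x'|$. We seek $w=r\,g(t)$ with $t=x_n/r$. Set
$$
\xi=w_r=g-tg',\qquad \tau=|\nabla w|=\sqrt{\xi^2+g'^2}.
$$
Direct differentiation gives
$$
r\Delta w=(1+t^2)g''+\ell\xi,\qquad r\,D^2w(\nabla w,\nabla w)=(t\xi-g')^2g''.
$$
So the equation $N[w]=s$ becomes
$$
Mg''=\frac\tau g\,H(\tau)-\ell\xi, \tag{4}
$$
where
$$
H(\tau)=s(\tau^{1-p}-\tau),\qquad M=1+t^2+(p-2)\frac{(t\xi-g')^2}{\tau^2}.
$$
By Cauchy–Schwarz, $(p-1)(1+t^2)\le M\le1+t^2$. Since $g>0$ implies $\tau>0$, equation (4) is a regular ODE on $\{g>0\}$. It is invariant under $t\mapsto-t$.

We have $H'\le-s$ and $H(1)=0$. The equation $H(c)=\ell c$ has the unique root
$$
c=\Big(\frac s{s+\ell}\Big)^{1/p}<1,
$$
and $g\equiv c$ solves (4). Also,
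$$
\tau\tau'=-(t\xi-g')\,g''. \tag{5}
$$
From (4) and (5),
$$
t>0,\quad g>0,\quad g'\le0,\quad \tau\ge1\qquad\Longrightarrow\qquad g''<0\ \text{ and }\ \tau'>0. \tag{6}
$$

Let $g_a$ solve (4) with $g_a(0)=a$ and $g_a'(0)=0$. It is even. For $a\in(c,1]$ we have $g_a''(0)=H(a)-\ell a<0$. Define two subsets of $(c,1]$:

- $a\in\mathcal A$ if there is $t_1>0$ with $g_a>0>g_a'$ on $(0,t_1]$ and $\tau(t_1)>1$;
- $a\in\mathcal B$ if there is $t_2>0$ with $g_a>0$ and $\tau<1$ on $[0,t_2]$, and $g_a'(t_2)>0$.

Both sets are relatively open, by smooth dependence on $a$ and because $g_a''(0)<0$. They are disjoint: the sign of $g_a'$ would force $t_2>t_1$, contradicting $\tau(t_1)>1$. By (5), $\tau$ is strictly increasing for small $t>0$. Since $\tau(0)=a$, we get $1\in\mathcal A$.

### Step 1: $\mathcal B$ is nonempty

This is where (3) is used. Let $\phi=\partial_ag_a|_{a=c}$, and set
$$
M_0=1+(p-1)t^2,\qquad b=-H'(c)=(p-1)\ell+ps .
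$$
At $g\equiv c$ we have $M=M_0$, and both $\tau$ and $\xi$ have first variation $\phi-t\phi'$. Linearizing (4) gives
$$
M_0\phi''=-b(\phi-t\phi')-\ell\phi,\qquad\phi(0)=1,\quad\phi'(0)=0 .
$$
Hence $z=-\phi'$ satisfies
$$
M_0z''+\big(2(p-1)-b\big)tz'+\ell z=0,\qquad z(0)=0,\quad z'(0)>0 .
$$
With $m=M_0^{\,1-b/(2(p-1))}$, this gives
$$
\big(m\,(tz'-z)\big)'=-\Lambda\,\frac{m\,t\,z}{M_0},
$$
where
$$
\Lambda=\ell+2(p-1)-b=(n-3)(2-p)-pq\beta>0 .
$$

Suppose $z>0$ on $(0,\infty)$. Then $mt^2(z/t)'=m(tz'-z)$ is at most a negative constant for $t\ge1$. Since $b/(p-1)=\ell+sp/(p-1)>4$, the function $mt^2$ is bounded. Therefore $z/t\to-\infty$, a contradiction.

So $z$ has a positive zero, which is simple by ODE uniqueness. Hence $\phi'(t_2)>0$ for some $t_2>0$. For $a$ slightly larger than $c$, the solution $g_a$ is $C^1$‑close to $c<1$ on $[0,t_2]$, and $g_a'(t_2)>0$. Thus $a\in\mathcal B$.

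Since $(c,1]$ is connected, we can fix $a\in(c,1)\setminus(\mathcal A\cup\mathcal B)$. Write $g=g_a$. Let $(0,T)$ be the maximal interval on which $g$ exists and $g>0>g'$. On this interval $\tau\le1$, because $a\notin\mathcal A$. By (6), in fact $\tau<1$ there.

### Step 2: $T<\infty$

Suppose $T=\infty$. Put $v=-tg'>0$, so that
$$
g\le\xi=g+v\le\tau\le\xi+v/t .
$$

*Case 1: $g\ge c$ everywhere.* Then $H(\tau)\le\ell c-s(\tau-c)\le\ell g-sv$. So
$$
Mg''\le\ell(\tau-\xi)-sv\le(\ell/t-s)\,v<0\qquad\text{for }t>\ell/s .
$$
A strictly decreasing concave function cannot stay positive, so this case is impossible.

*Case 2: $g\le c-3\varepsilon$ for all $t\ge t_0$, for some $\varepsilon>0$ and $t_0\geq1$.* Let $h=H(c-\varepsilon)-\ell c>0$. Consider any $t\ge t_0$ with $v(t)\le\varepsilon_1:=\min\{\varepsilon,h/4\}$. There $\tau\le g+2v\le c-\varepsilon$, so $H(\tau)\ge\ell g+h$. By (4), $Mg''\ge h$. Since $M\le2t^2$,
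$$
tv'=v-t^2g''\le-h/4 .
$$
Now $\int_1^\infty v\,dt/t\le g(1)<\infty$, so $v\le\varepsilon_1$ at some time beyond $t_0$. From then on $v$ stays below $\varepsilon_1$ and $tv'\le-h/4$. So $v$ becomes negative, a contradiction.

### Step 3: $g(t)\to0$ as $t\uparrow T$

Suppose not. Since $|g'|\le1$, the solution continues past $T$. Maximality gives $g'(T)=0$ and $g''(T)\ge0$. Also $\tau(T)=g(T)<1$.

If $g''(T)>0$, then $a\in\mathcal B$, which is false. If $g''(T)=0$, then (4) gives $g(T)=c$, so $g\equiv c$ by uniqueness. This is also false.

### Conclusion

Define $w=|x'|\,g(x_n/|x'|)$ where $|x_n|<T|x'|$, and $w=0$ elsewhere. By Step 3, $w$ is continuous. Where it is positive, it is smooth with $0<|\nabla w|<1$ and $N[w]=s$. So $w$ is Lipschitz, and by Lemma 5(a) it is an entire solution. The function $u=\kappa w^\beta$ has the stated properties. ∎

## 4. Regular points: proof of Theorem 3(a)

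### A barrier

For smooth $\varphi$ we have, locally uniformly,
$$
N[x_n+\varepsilon\varphi]=s+\varepsilon\,\mathcal P\varphi+O(\varepsilon^2),\qquad
\mathcal P\varphi=x_n\big(\Delta'\varphi+(p-1)\varphi_{nn}\big)+sp\,\varphi_n .
$$
Primes denote derivatives in $x'$. For $0<\delta\le r\le1$ define
$$
Z=\{|x'|<r,\ |x_n|<\delta\},\qquad Q=\frac{3|x'|^2-12n\delta x_n}{r^2},\qquad \nu=\frac{12n\delta^2}{r^2}.
$$
On $\overline Z$ we have $\mathcal PQ\le-6n\delta/r^2$ and $\big|Q-3|x'|^2/r^2\big|\le\nu$. For $|a|\le2$ put
$$
\phi^\pm=\big(x_n+\varepsilon(a\pm Q)\big)_+ .
$$
Let $\varepsilon>0$ be small, depending only on $r,\delta,n,p,q$. Then $0\le N[\phi^+]/s\le1-\varepsilon^2$ and $N[\phi^-]/s\ge1+\varepsilon^2$ on the respective positivity sets in $Z$. Lemma 5 gives the following.

**(B)** Let $w\in C(\overline Z)$ be an $f$‑solution in $Z$ with $|f-1|\le\varepsilon^2$. If $w\le\phi^+$ on $\partial Z$, then $w\le\phi^+$ in $Z$. If $w\ge\phi^-$ on $\partial Z$, then $w\ge\phi^-$ in $Z$.

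### The linearized equation

Write $B_r^+=B_r\cap\{x_n>0\}$.

**Lemma 7.** Let $\mathcal P\varphi=0$ and $|\varphi|\le1$ in $B_1^+$. There is a universal $C_0\geq1$ such that $\varphi$ extends to a $C_0$‑Lipschitz function on $\overline{B_{1/2}^+}$, and there
$$
|\varphi(x)-\varphi(0)-\xi\cdot x'|\le C_0|x|^2
$$
for some $\xi\in\mathbb R^{n-1}$ with $|\xi|\le C_0$.

*Proof.* Let $k=sp/(p-1)>1$. The function $x_n^{1-k}$ is annihilated by $\mathcal P$ and tends to $+\infty$ as $x_n\downarrow0$. By subtracting small multiples of it, we see that bounded subsolutions obey the maximum principle with no condition on $\{x_n=0\}$.

Mollify $\varphi$ in $x'$. This preserves the equation on a slightly smaller half‑ball and makes the tangential derivatives bounded. Let $\zeta$ be a radial cutoff function. Then $\zeta_n/x_n$ is bounded, hence so is $x_n^{-1}\mathcal P(\zeta^2)$. Tangential derivatives commute with $\mathcal P$, so Bernstein's computation gives
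$$
x_n^{-1}\mathcal P(\zeta^2|\nabla'\varphi|^2)\ge-C|\nabla'\varphi|^2,\qquad x_n^{-1}\mathcal P(\varphi^2)\ge2|\nabla'\varphi|^2 .
$$
The maximum principle for $\zeta^2|\nabla'\varphi|^2+C\varphi^2$ bounds $\nabla'\varphi$ independently of the mollification. Repeating the argument for tangential derivatives, we get $|\nabla'\varphi|+|D'^2\varphi|\le C$ in $B_{3/4}^+$.

Next, the equation reads $(p-1)\,\partial_n(x_n^k\varphi_n)=-x_n^k\Delta'\varphi$. So $x_n^k\varphi_n$ has a limit as $x_n\downarrow0$. The limit is zero, because $\varphi$ is bounded and $k>1$. Integration gives $|\varphi_n|\le Cx_n$, and the lemma follows. ∎

### Improvement of flatness

Call $w$ *$\varepsilon$‑flat in direction $e$* if $(x\cdot e-\varepsilon)_+\le w\le(x\cdot e+\varepsilon)_+$ in $B_1$.

**Lemma 8.** There are universal constants $\rho\in(0,\frac14]$, $\varepsilon_0>0$ and $C$ with the following property. Let $0<\varepsilon\le\varepsilon_0$. Let $w$ be an $f$‑solution in $B_1$ with $0\in\Gamma$ and $|f-1|\le\varepsilon^2$, and suppose $w$ is $\varepsilon$‑flat in direction $e$. Then $w(\rho\,\cdot)/\rho$ is $\frac\varepsilon2$‑flat in a direction $\tilde e$ with $|\tilde e-e|\le C\varepsilon$.

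*Proof.* Take $\rho=1/(4C_0)$ and $C=2C_0$. Suppose the claim fails along a sequence $w_j,f_j$ with $\varepsilon_j\to0$ and $e=e_n$.

The functions $\varphi_j=(w_j-x_n)/\varepsilon_j$ satisfy $|\varphi_j|\le1$ in $B_1^+$. By the gradient estimate, $w_j\to x_n$ in $C^{1,\gamma/2}_{\rm loc}(B_1^+)$. By (2),
$$
\operatorname{div}(A_j\nabla\varphi_j)+b_j\cdot\nabla\varphi_j=\frac{s(f_j-1)}{\varepsilon_jw_j},
$$
where $A_j\to\operatorname{diag}(1,\dots,1,p-1)$ and $b_j\to sp\,e_n/x_n$ in $C^{0,\gamma/2}_{\rm loc}(B_1^+)$. The right side tends to zero locally uniformly. So a subsequence of $\varphi_j$ converges in $C^1_{\rm loc}(B_1^+)$ to a function $\varphi$ as in Lemma 7.

Extend $\varphi$ to $B_{1/2}$ by setting $\varphi(x)=\varphi(x',0)$ for $x_n<0$. We claim that for each $\eta\in(0,1)$ and all large $j$,
$$
\big(x_n+\varepsilon_j(\varphi-\eta)\big)_+\le w_j\le\big(x_n+\varepsilon_j(\varphi+\eta)\big)_+\quad\text{in }B_{1/4}. \tag{7}
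$$
Take $r=\eta/(8C_0)$, and then $\delta\le r$ with $\nu\le\eta/4$. For $x_n\ge\delta$, (7) follows from interior convergence. For $x_n\le-\delta$, all three terms vanish.

For the remaining strip, let $y=(y',0)$ with $|y'|\le\frac14$. Apply (B) in $y+Z$ with $\varepsilon=\varepsilon_j$ and $a=\varphi(y)\pm\eta/2$. The boundary inequalities hold for large $j$, uniformly in $y$:

- On the lateral boundary, $\pm(a\pm Q)\ge1$, so flatness gives them.
- On the top, $|\varphi_j-\varphi(y)|\le\eta/4$ and $Q\ge-\eta/4$.
- On the bottom, $w_j$ and $\phi^\pm$ vanish.

On the axis $x'=y'$ we have $|Q|\le\eta/4$ and $|\varphi-\varphi(y)|\le\eta/8$. This proves (7).

Since $0$ is a free boundary point of $w_j$, (7) forces $|\varphi(0)|\le\eta$. Hence $\varphi(0)=0$. Lemma 7 now gives $|\varphi-\xi\cdot x'|\le\rho/4$ in $B_\rho$. Let $\tilde e_j=(\varepsilon_j\xi,1)/|(\varepsilon_j\xi,1)|$. Then (7) with $\eta=\rho/8$ shows that the conclusion of the lemma holds for large $j$. This is a contradiction. ∎

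*Proof of Theorem 3(a).* Suppose $w_{x_0,r_j}\to(x\cdot e)_+$. Fix $\sigma\in(0,\alpha/2]$ with $\rho^\sigma\ge\frac12$. By Lemma 6(d), for $r=r_j$ with $j$ large, $w_{x_0,r}$ lies between $(x\cdot e\mp\varepsilon_0/2)_+$ in $B_2$. So $w_{y,r}$ is $\varepsilon_0$‑flat for every $y\in\Gamma$ close enough to $x_0$. For $r$ small we also have $|f/f(y)-1|\le\varepsilon_0^2\rho^{i\alpha}$ in $B_{\rho^ir}(y)$ for all $i\ge0$.

By Lemma 8 and induction, $w_{y,\rho^ir}$ is $\varepsilon_0\rho^{i\sigma}$‑flat. Consecutive directions differ by at most $C\rho^{i\sigma}$, so they converge to a unit vector $e(y)$. Thus, for $|x-y|<r$,
$$
\big((x-y)\cdot e(y)-C'|x-y|^{1+\sigma}\big)_+\le\frac{w(x)}{f(y)^{1/p}}\le\big((x-y)\cdot e(y)+C'|x-y|^{1+\sigma}\big)_+ ,
$$
with $C'$ independent of $y$. In particular, every such $y$ is regular.

Comparing these bounds at two points gives $|e(y)-e(\tilde y)|\le C''|y-\tilde y|^\sigma$. Hence, near $x_0$, each line parallel to $e(x_0)$ meets $\Gamma$ exactly once, passing from $K$ to $\{w>0\}$. The resulting graph has normal $e(y)$ at $y$, so it is $C^{1,\sigma}$. ∎

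## 5. Entire solutions and the proof of Theorem 1

The first three lemmas hold in every dimension.

**Lemma 9 (gradient bound).** Every entire solution is $1$‑Lipschitz.

*Proof.* By Lemma 6(a), $G=\sup_{\{w>0\}}|\nabla w|$ is finite. Suppose $G>1$, and choose $x_j$ with $|\nabla w(x_j)|\to G$. A subsequence of $w(x_j+w(x_j)\,\cdot)/w(x_j)$ converges to a $G$‑Lipschitz entire solution $W$ with $W(0)=1$ and $\nabla W(0)=Ge$, where $|e|=1$.

The function $W$ is smooth near $0$, and $W_e$ has a maximum at $0$. Write $\Delta_pW=a^{ij}(\nabla W)W_{ij}$ and differentiate (2) in the direction $e$. Since $\nabla W_e(0)=0$, at the origin we get
$$
a^{ij}(W_e)_{ij}=-W_e\,\Delta_pW=sG(G^p-1)>0 .
$$
This is impossible at a maximum. ∎

**Lemma 10 (touching).** Let $w$ be an entire solution. Suppose $w-x_n$ has a local extremum with value $0$ at a point of $\{x_n>0\}$. Then $w=x_n$ on $\{x_n\ge0\}$.

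*Proof.* At that point $w>0$ and $\nabla w=e_n$. Nearby, $w-x_n$ solves a linear uniformly elliptic equation with bounded coefficients. By the strong maximum principle it vanishes in a neighbourhood.

Let $U$ be the interior of $\{w=x_n\}\cap\{x_n>0\}$. At any point of $\overline U\cap\{x_n>0\}$ we have $w>0$ and $\nabla w=e_n$. So $w$ is analytic near that point, and the point belongs to $U$. By connectedness, $U=\{x_n>0\}$. ∎

**Lemma 11 (rigidity).** Let $w$ be an entire solution that vanishes on $\{x_n=0\}$ near the origin. Suppose $0$ lies in the closure of $\{w>0\}\cap\{x_n>0\}$. Then $w=x_n$ on $\{x_n\ge0\}$.

*Proof.* After scaling, $w=0$ on $B_2\cap\{x_n=0\}$. By Lemma 9, $w\le x_n$ in $B_2^+$. By Lemma 10 it suffices to rule out that $w<x_n$ throughout $B_2^+$. So assume this strict inequality.

The function $u$ is $C^1$, and $\nabla u=0$ on $B_2\cap\{x_n=0\}$. Hence $\tilde w=w\chi_{\{x_n>0\}}$ is a $1$‑solution in $B_2$. Apply (B) to $\tilde w$ with $r=1$, $a=-1$, and $\delta$ so small that $\nu\le1$.

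On the lateral boundary, $\phi^+\ge(x_n)_+\ge\tilde w$. On the bottom, $\tilde w=0$. On the top, $x_n-w$ has a positive minimum, so $\tilde w\le\phi^+$ there for small $\varepsilon$. Therefore $\tilde w\le\phi^+$ in $Z$. But $\phi^+$ vanishes near the origin, contrary to the hypothesis. ∎

**Proposition 12.** The zero set of an entire solution in $\mathbb R^2$ is convex.

*Proof.* After a similarity, two given zeros are $(\pm1,0)$. We show that $w$ vanishes on the segment between them. By Lemma 9,
$$
w(\pm1,x_2)\le|x_2|. \tag{8}
$$

Suppose first that $w\ge x_2$ in all of $\mathbb R^2$. By (8), equality holds at $(1,1)$. Lemma 10 then gives $w=0$ on $\{x_2=0\}$, and we are done. The case $w\ge-x_2$ is symmetric.

Otherwise there are points $y,z$ with $w(y)<y_2$ and $w(z)<-z_2$. By Lemma 9, uniformly for $|x_1|\le1$,
$$
w(x_1,R)\le w(y)+|(x_1,R)-y|=R+\big(w(y)-y_2\big)+O(1/R).
$$
So $w(x_1,R)<R$ for large $R$. In the same way, $w(x_1,-R)<R$.

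Together with (8), this gives $w\le|x_2|$ on the boundary of $[-1,1]\times[-R,R]$. Since $|x_2|$ is a $1$‑solution, Lemma 5(b) gives $w\le|x_2|$ in the rectangle. Thus $w=0$ on the segment. ∎

*Proof of Theorem 1.* The last assertion is Proposition 12. Let $x_0\in\Gamma$. The zero set $K_0$ of any blow‑up $w_0$ is closed and convex, with $0\in\partial K_0$.

*Suppose some $K_0$ has nonempty interior.* Let $w_{00}$ be a blow‑up of $w_0$ at $0$. By a diagonal argument it is also a blow‑up of $w$ at $x_0$. Let $S$ be the closure of $\bigcup_{r>0}K_0/r$. This is a sector with opening in $(0,\pi]$. By Lemma 6(d), $S$ and $\{w_{00}=0\}$ agree up to a null set. Both are closed and convex with positive measure, so they are equal.

Rotate so that $S\subset\{x_2\le0\}$ and one side of $S$ lies in $\{x_2=0\}$. Apply Lemma 11 at a point of that side other than the vertex. It gives $w_{00}=x_2$ on $\{x_2\ge0\}$. So $S$ contains the line $\{x_2=0\}$ and is the lower half‑plane. Thus $w_{00}=(x_2)_+$ and $x_0$ is regular. Theorem 3(a) gives alternative 1.

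*Suppose every $K_0$ has empty interior.* Then each $K_0$ lies in a line through $0$. If $K_0\ne\{0\}$, it contains a segment. Applying Lemma 11 on both sides of the segment gives $w_0=|x\cdot e|$.

If $w_{x_0,r_j}\to w_0$, then the zeros of $w_{x_0,r_j}$ in $\overline B_1$ eventually lie in any given neighbourhood of $K_0$. Every sequence $r_j\to0$ has such a subsequence, so the width of $K\cap B_r(x_0)$ is $o(r)$. This is alternative 2.

The alternatives exclude each other, since the density of $K$ is $\frac12$ in the first and $0$ in the second. ∎

## 6. The size of the free boundary: proof of Theorem 3(b), (c)

By (2) and Lemma 9, entire solutions $w$ are $p$‑subharmonic. We prove an approximate version of this for Hölder $f$. It will produce a Radon measure that controls $\mathcal H^{n-1}$ on $\Gamma$.

**Lemma 13.** There are universal constants $\theta\in(0,1)$ and $C$ with the following property. Let $w$ be a $(1+\varepsilon)$‑Lipschitz $f$‑solution in $B_1$, with $0\le\varepsilon\le L$ and $w(0)=1$. Suppose $|f-1|\le\omega$, where $0<\omega\le\frac12$. Then
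$$
|\nabla w(0)|\le1+\theta\varepsilon+C\omega^{\gamma/2}.
$$

*Proof.* We may assume $|\nabla w(0)|>1$. Let $e$ be the direction of $\nabla w(0)$. There is a universal $r_0>0$ such that in $B_{2r_0}$ we have $\frac12\le w\le2$, $\|w\|_{C^{1,\gamma}}\le C$ and $w_e\ge\frac12$.

Put $h=r_0\sqrt\omega$, $w^h=w(\cdot+he)$ and $v=(w^h-w)/h$. In $B_{r_0}$ we have $\frac12\le v\le1+\varepsilon$ and $|v-w_e|\le Ch^\gamma$. Take the difference quotient of $\Delta_pw=s(f-|\nabla w|^p)/w$. This gives
$$
\mathcal Lv:=\operatorname{div}(A\nabla v)+b\cdot\nabla v=\frac{s\,v}{w\,w^h}\big(|\nabla w|^p-1\big)+O(\omega/h).
$$
Here $A$ is uniformly elliptic and $C^{0,\gamma}$, and $b$ is bounded, all with universal bounds.

The first term on the right equals $d(x)(|\nabla w|-1)$, where $0<c_1\le d\le C$. Since $|\nabla w|\ge v-Ch^\gamma$, the function $z=1+\varepsilon-v\ge0$ satisfies
$$
\mathcal Lz-dz\le-c_1\varepsilon+C_1\omega^{\gamma/2}.
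$$
If $C_1\omega^{\gamma/2}\ge c_1\varepsilon/2$, the lemma follows from $|\nabla w(0)|\le1+\varepsilon$. Otherwise the maximum principle gives $z\ge\frac12c_1\varepsilon\,\zeta$, where
$$
\mathcal L\zeta-d\zeta=-1\ \text{ in }B_{r_0},\qquad\zeta=0\ \text{ on }\partial B_{r_0}.
$$

The value $\zeta(0)$ has a universal positive lower bound. Indeed, these functions $\zeta\ge0$ are uniformly bounded in $C^{1,\gamma}$. If $\zeta(0)\to0$ along a sequence, a limit would be a nonnegative solution of an equation of the same form that vanishes at $0$. This contradicts the strong maximum principle.

So $z(0)\ge c_2\varepsilon$ for a universal $c_2\in(0,1)$, and
$$
|\nabla w(0)|\le v(0)+Ch^\gamma\le1+(1-c_2)\varepsilon+C\omega^{\gamma/2}.\qquad∎
$$

*Proof of Theorem 3(b).* Fix a point of $\Gamma$, say $0$. Take $R>0$ so small that for every $y\in B_R$ we have $|f/f(y)-1|\le\frac12$ in $B_{2(L+1)R}\Subset D$. By Lemma 6(a), $f(y)^{-1/p}w$ is then $L$‑Lipschitz in $B_{2R}$. Constants below may depend on $f$ and $R$.

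**Step 1: an almost sharp gradient bound.** We show that for some $\sigma_1\in(0,1)$,
$$
|\nabla w|^p\le f+Cw^{\sigma_1}\quad\text{in }B_R\cap\{w>0\}. \tag{9}
$$
Fix $y$ in this set. Put $W=f(y)^{-1/p}w$, $t=W(y)$ and
$$
\varepsilon(r)=\big(\operatorname{Lip}(W;B_r(y))-1\big)_+ .
$$
Let $\lambda=1/(2L+2)$ and $2t\le r\le R$. If $x\in B_{\lambda r}(y)$ and $W(x)>0$, then $B_{W(x)}(x)\subset B_r(y)$. Rescale this ball to $B_1$ and apply Lemma 13. Taking the supremum over $x$ gives
$$
\varepsilon(\lambda r)\le\theta\,\varepsilon(r)+Cr^{\alpha\gamma/2}.
$$
Iterate from $r=R$ until the radius falls below $2t$. For $0<\sigma_1<\alpha\gamma/2$ with $\lambda^{\sigma_1}>\theta$, this yields $|\nabla W(y)|\le1+Ct^{\sigma_1}$. If $2t>R$, the same bound is trivial. This proves (9).

**Step 2: a $p$‑subharmonic function.** Let $z=\Psi(w)$, where $\Psi(0)=0$ and $\Psi'(t)=\exp(Jt^{\sigma_1})$ for a constant $J>0$. In $\{w>0\}$, in the weak sense,
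$$
\Delta_pz=\Psi'(w)^{p-1}\Big[\frac{s(f-|\nabla w|^p)}w+(p-1)J\sigma_1w^{\sigma_1-1}|\nabla w|^p\Big].
$$
Where $|\nabla w|^p\le f$, the bracket is nonnegative. Elsewhere $|\nabla w|^p\ge\inf_{B_R}f>0$, so by (9) the bracket is nonnegative once $J$ is large.

Now test with $\zeta\min\{1,(w/\varepsilon-1)_+\}$, where $0\le\zeta\in C_c^\infty(B_R)$. The derivative of the second factor has the favourable sign, because $\nabla z\cdot\nabla w\ge0$. Letting $\varepsilon\to0$ shows that $\mu=\Delta_pz$ is a nonnegative distribution in $B_R$. Hence it is a Radon measure.

**Step 3: a lower density bound.** There are $c_3,r_1>0$ such that
$$
\mu(B_r(y))\ge c_3r^{n-1}\quad\text{for all }y\in\Gamma\cap B_{R/2},\ \ 0<r<r_1. \tag{10}
$$
If not, there are such points $y_j$ and radii $r_j\to0$ with $r_j^{1-n}\mu(B_{r_j}(y_j))\to0$. Along a subsequence, $w_{y_j,r_j}$ converges to an entire solution $w_0$ with $0$ on its free boundary.

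Since $\Psi'(0)=1$, Lemma 6(d) shows that $f(y_j)^{-1/p}(\nabla z)(y_j+r_j\,\cdot)\to\nabla w_0$ boundedly almost everywhere in $B_1$. So $\Delta_pw_0=0$ in $B_1$. As $w_0\ge0=w_0(0)$, we get $w_0\equiv0$ in $B_1$. This is a contradiction.

By (10) and Vitali's covering lemma,
$$
\mathcal H^{n-1}(\Gamma\cap B_{R/2})\le C\mu(B_{3R/4})<\infty.\qquad∎
$$

*Proof of Theorem 3(c).* By (b), $K$ has locally finite perimeter in $D$. By the theorems of De Giorgi and Federer [AFP, §3.5], at $\mathcal H^{n-1}$‑almost every point one of three things happens:

- $K$ has density $0$;
- $K$ has density $1$;
- the rescalings of $K$ converge in $L^1_{\rm loc}$ to a half‑space $\{x\cdot e\le0\}$.

On $\Gamma$, Lemma 6(c) excludes density $1$. In the third case every blow‑up vanishes on $\{x\cdot e\le0\}$ and has $0$ on its free boundary. By Lemma 11 it equals $(x\cdot e)_+$, so the point is regular. ∎

## References

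[A] J. Andersson, *Almost everywhere regularity for the free boundary of the normalized p‑harmonic obstacle problem p>2*, arXiv:1611.04397.

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[AP] H. W. Alt, D. Phillips, *A free boundary problem for semilinear elliptic equations*, J. Reine Angew. Math. 368 (1986).

[C1] L. Caffarelli, *The regularity of free boundaries in higher dimensions*, Acta Math. 139 (1977).

[C2] L. Caffarelli, *The obstacle problem revisited*, J. Fourier Anal. Appl. 4 (1998).

[CGS] L. Caffarelli, N. Garofalo, F. Segàla, *A gradient bound for entire solutions of quasi‑linear equations and its consequences*, Comm. Pure Appl. Math. 47 (1994).

[CLR] S. Challal, A. Lyaghfouri, J. F. Rodrigues, *On the A‑obstacle problem and the Hausdorff measure of its free boundary*, arXiv:1003.2305.

[CLRT] S. Challal, A. Lyaghfouri, J. F. Rodrigues, R. Teymurazyan, *On the regularity of the free boundary for quasilinear obstacle problems*, arXiv:1206.6641.

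[D] D. De Silva, *Free boundary regularity for a problem with right hand side*, Interfaces Free Bound. 13 (2011).

[DiB] E. DiBenedetto, *$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations*, Nonlinear Anal. 7 (1983).

[DS] D. De Silva, O. Savin, *On certain degenerate one‑phase free boundary problems*, SIAM J. Math. Anal. 53 (2021).

[dSS] J. V. da Silva, A. Salort, *Sharp regularity estimates for quasi‑linear elliptic dead core problems and applications*, arXiv:2501.13063.

[EJS] L. El Hajj, S. Jeon, H. Shahgholian, *Existence theory for non‑variational systems with free boundaries*, arXiv:2607.16767.

[FKR] A. Figalli, B. Krummel, X. Ros‑Oton, *On the regularity of the free boundary in the p‑Laplacian obstacle problem*, J. Differential Equations 263 (2017).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

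[KKPS] L. Karp, T. Kilpeläinen, A. Petrosyan, H. Shahgholian, *On the porosity of free boundaries in degenerate variational inequalities*, J. Differential Equations 164 (2000).

[LS] K. Lee, H. Shahgholian, *Hausdorff measure and stability for the p‑obstacle problem (2<p<∞)*, J. Differential Equations 195 (2003).

[M] L. Modica, *A gradient bound and a Liouville theorem for nonlinear Poisson equations*, Comm. Pure Appl. Math. 38 (1985).

[Se] J. Serrin, *Local behavior of solutions of quasi‑linear equations*, Acta Math. 111 (1964).

[SY] O. Savin, H. Yu, *Stable and minimizing cones in the Alt–Phillips problem*, arXiv:2502.18192.

[T] P. Tolksdorf, *Regularity for a more general class of quasilinear elliptic equations*, J. Differential Equations 51 (1984).

[WY] Y. Wu, H. Yu, *On the fully nonlinear Alt–Phillips equation*, arXiv:2008.06567.

[Z] A. Zahl, *Free boundary regularity for non‑convex fully nonlinear Alt–Phillips problems*, arXiv:2608.01508.
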